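\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\pp}{{\mathfrak{p}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{Point--Circle Incidences and Similar Triangles\\ for Points of Polynomial Height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is conjectured that $m$ points and $n$ circles in the plane obey the Szemer\'edi--Trotter bound up to a factor $m^\eps$, for all $m$ and $n$. We prove this for points with rational coordinates of height polynomial in $m$. More generally, for points of height at most $H$ in a number field of degree $D$, the bound holds with an additional factor $C_\eps^DH^\eps$. The same statement is false for parabolas, even for integer points of polynomial size.

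With the same additional factor, we also show that (i) conics obey the incidence bound for curves with three, rather than five, degrees of freedom, and (ii) $n$ points in $\R^3$ or $\R^4$ span $O(n^{2+\eps})$ mutually similar triangles. The exponents for circles and for triangles are best possible.

The proofs reduce an extremal configuration modulo primes, and show that its circles, conics or triangles seldom degenerate.
\end{abstract}

\section{Introduction}\label{Intro}

Incidence bounds in the plane are usually measured against the following theorem of 1983. For a finite set $P$ of points and a finite set $\Gamma$ of curves, let $I(P,\Gamma)$ be the number of pairs $(p,\gamma)\in P\times\Gamma$ with $p\in\gamma$.

\begin{theorem}[Szemer\'edi and Trotter~\cite{SzT}]\label{ST}
A set $P$ of $m$ points and a set $\Gamma$ of $n$ lines in $\R^2$ satisfy
$$
I(P,\Gamma)=O\left(m^{2/3}n^{2/3}+m+n\right).
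$$
\end{theorem}

Kalia, Sharir, Solomon and Yang~\cite{KSSY} read this as a statement about flags, and asked what replaces it in the geometries of other Lie groups. The oldest question of this kind concerns the M\"obius group, whose curves are circles. The \emph{point--circle conjecture} (see, e.g., \cite{Sh}), in the form that we use, says that Theorem~\ref{ST} holds for arbitrary circles, up to a factor $m^\eps$.

Clarkson et al.~\cite{CEGSW} obtained the bound $O(m^{3/5}n^{4/5}+m+n)$. Cutting circles into pseudo-segments \cite{AS,ANPPSS,MT} improves this, up to a logarithmic factor, to
\begin{equation}\label{eq:old}
O\left(m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n\right),
\end{equation}
and a recent cutting bound~\cite{Cut} lowers the exponent for $m=n$ from $15/11$ to $61/45$. Such arguments treat circles and vertical parabolas alike. This prevents them from reaching the conjecture, because $m$ points and $n$ parabolas can have $\Theta(m^{1/2}n^{5/6})$ incidences (see Section~\ref{Curves}).

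In this paper we separate circles from parabolas by an arithmetic argument. Throughout, $K$ is a number field of degree $D$. A point set has \emph{height at most $H$} if all its coordinates lie in $K$ and have multiplicative Weil height, relative to $K$, at most $H$. For $K=\Q$ this means that all numerators and denominators are at most $H$ in absolute value. Our main result is as follows.

\begin{theorem}\label{Circles}
For every $\eps>0$ there is a constant $C=C(\eps)$ with the following property. If $K\subset\R$, $P\subset K^2$ is a set of $m$ points of height at most $H$, and $\Gamma$ is any set of $n$ circles, then
$$
I(P,\Gamma)\le C^D(Hm)^\eps\left(m^{2/3}n^{2/3}+n\right)+3m .
$$
The same bound holds for graphs of real M\"obius transformations.
\end{theorem}

Thus the conjecture holds, for all $m$ and $n$, whenever
\begin{equation}\label{eq:class}
H=m^{O(1)}\qquad\text{and}\qquad D=o(\log m).
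\end{equation}
For instance, it holds for rational points given with $O(\log m)$ bits per coordinate. For \emph{integer} points this is immediate from the divisor bound, since a circle then contains few of them. For rational points a single circle may contain all of $P$, and the term $m^{2/3}n^{2/3}$ is attained.

Theorem~\ref{Circles} says that circles behave as if they had two degrees of freedom instead of three. Conics lose two of their five degrees of freedom. (The general bound of Sharir and Zahl~\cite{SZ} has the leading term $m^{10/21}n^{19/21+\eps}$ in this case.)

\begin{theorem}\label{Conics}
For $P$ as in Theorem~\ref{Circles}, and any set $\Gamma$ of $n$ nondegenerate conics,
$$
I(P,\Gamma)\le C^D(Hm)^\eps\left(m^{3/5}n^{4/5}+n\right)+3m .
$$
\end{theorem}

In Section~\ref{Triangles} we turn to a problem going back to Erd\H{o}s and Purdy: how many mutually similar triangles can $n$ points in $\R^d$ span? Planar lattices give $\Omega(n^2)$. For $d=3$ this is a standard application of point--circle incidences, and the exponent has been lowered from $11/5$~\cite{ATT} to $13/6$~\cite{AAPS} and then to $15/7$~\cite{SSZ,SS}. For $d=4$ the bound in~\cite{AAPS} is $O(n^{12/5})$. Under (\ref{eq:class}) we determine the exponent in both dimensions.

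\begin{theorem}\label{Similar}
For every $\eps>0$ there is a constant $C=C(\eps)$ with the following property. If $K\subset\R$, $d\le4$, and $P\subset K^d$ is a set of $n$ points of height at most $H$, then $P$ spans at most
$$
C^DH^\eps n^{2+\eps}
$$
triangles similar to any given triangle.
\end{theorem}

We do not settle these problems for arbitrary real points. Every configuration can be realized with algebraic coordinates, but not with useful bounds on $D$ and $H$.

The three proofs follow one plan. We pass to a subconfiguration that maximizes a suitable ratio, so that its small subsets carry few circles. A circle that degenerates modulo a prime becomes a pair of light-like lines, and half of its points fall on one of them. The points on that line usually form a small subset, so degeneration is rare. Hence the parameter of a typical circle through two given points has almost no prime factors outside a fixed set, and it can take only a few values.

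Several ingredients are borrowed. The combination of a maximal subconfiguration, the coordinates $x\pm iy$, and the places of a number field comes from OpenAI's work on unit distances~\cite{O1}, as presented by Solymosi~\cite{So}; see also the weak pinned distance theorem~\cite{O2}. Bounding collisions modulo all primes by a height is the idea of Gallagher's larger sieve~\cite{Ga}, which Helfgott and Venkatesh~\cite{HV} applied to planar sets. The passage from rich curves to incidences is the usual application of polynomial partitioning~\cite{GK}.

\section{A Sieve for Degenerate Reductions}\label{Sieve}

A \emph{prime} is a nonzero prime ideal $\pp$ of the ring of integers of $K$, and $\Nm\pp$ is its norm. For a finite set $S$ of primes, and for $x\in K^\times$, put
$$
\wt(S)=\sum_{\pp\in S}\log\Nm\pp,\qquad \supp x=\{\pp\mid\ord_\pp x\ne0\}.
$$
The logarithmic height of $x$ relative to $K$ is
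$$
h(x)=\sum_{\sigma:K\to\C}\max(0,\log|\sigma x|)+\sum_\pp\max(0,-\ord_\pp x)\log\Nm\pp ,
$$
with $h(0)=0$. Our coordinates satisfy $h(x)\le\log H$. We use the standard facts
$$
h(1/x)=h(x),\quad h(xy)\le h(x)+h(y),\quad h(x\pm y)\le h(x)+h(y)+D\log2 .
$$
Put $L=\log H+D$. A nonzero number $x$ obtained from coordinates by $O(1)$ field operations then has
\begin{equation}\label{eq:height}
\wt(\supp x)\le2h(x)=O(L).
\end{equation}

To \emph{reduce} a projective point, or a form, modulo $\pp$, we scale it so that its entries are $\pp$-integral and one of them is a $\pp$-unit, and take residues. Reductions are viewed over the algebraic closure of the residue field. From now on $0<\eps\le1$.

Our first lemma is a version of the divisor bound that is uniform in $K$.

\begin{lemma}\label{Count}
Let $A\ge1$ and $\wt(S)\le AL$. The number of $x\in K^\times$ with
$$
h(x)\le AL\qquad\text{and}\qquad\wt(\supp x\setminus S)\le\eps L
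$$
is at most $C^DH^{5\eps}$, where $C$ depends only on $A$ and $\eps$.
\end{lemma}
\begin{proof}
Put $\theta=\eps/(2A+1)$. We choose $x$ in three steps; the constants $C_1,C_2$ below depend only on $\theta$.

First we choose $R=\supp x\setminus S$. The product of the primes in $R$ has norm at most $e^{\eps L}$. So the number of choices is at most $e^{2\eps L}\zeta_K(2)\le2^De^{2\eps L}$.

Next we choose the fractional ideal $(x)$. Its numerator and denominator have norm at most $e^{AL}$, and are composed of primes of $S\cup R$. By Rankin's trick, the number of choices for each of them is at most
$$
e^{\theta AL}\prod_{\pp\in S\cup R}\left(1-(\Nm\pp)^{-\theta}\right)^{-1}.
$$
If $(\Nm\pp)^\theta\ge2$, the factor at $\pp$ is at most $(\Nm\pp)^\theta$. There are at most $2^{1/\theta}D$ other primes, and each contributes at most $(1-2^{-\theta})^{-1}$. Since $\wt(S\cup R)\le(A+1)L$, the expression is at most $C_1^De^{\eps L}$.

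Finally we choose a generator. The integers $k_\sigma=\lfloor\log|\sigma x|\rfloor$ satisfy $\sum_\sigma|k_\sigma|\le2h(x)+D\le(2A+1)L$. So the number of possible vectors $(k_\sigma)$ is at most
$$
e^{\theta(2A+1)L}\Bigl(\sum_{k\in\Z}e^{-\theta|k|}\Bigr)^D=C_2^De^{\eps L}.
$$
The ratio of two generators with the same vector is an algebraic integer, all of whose conjugates have modulus less than $3$. There are at most $144^D$ such integers. Indeed, the disk of radius $3$ is covered by $144$ squares of side $1/2$, and two distinct algebraic integers differ by at least $1$ in some embedding.

We multiply these counts and use $e^{5\eps L}\le e^{5D}H^{5\eps}$.
\end{proof}

The second lemma produces the set $S$. In its applications, $\pi_\pp$ measures how often independent points of the configuration are in special position modulo $\pp$.

\begin{lemma}\label{Rare}
Let $\Omega$ be a nonempty finite set, and let each $\omega\in\Omega$ have a finite set $\Bad(\omega)$ of primes. Suppose that there are $A,B,\kappa>0$ and numbers $\pi_\pp\ge0$ such that, for a uniformly random $\omega$,
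$$
\sum_\pp\pi_\pp\log\Nm\pp\le AL,\qquad
\Pr[\pp\in\Bad(\omega)]\le B\pi_\pp^{1+\kappa}\quad\text{for every }\pp .
$$
Then there is a set $S$ with $\wt(S)\le A'L$, where $A'$ depends only on $A,B,\kappa,\eps$, such that $\wt(\Bad(\omega)\setminus S)\le\eps L$ for at least half of the elements of $\Omega$.
\end{lemma}
\begin{proof}
Define $\eta$ by $AB\eta^\kappa=\eps/2$, and let $S=\{\pp\mid\pi_\pp\ge\eta\}$. Then $\wt(S)\le AL/\eta$. The expectation of $\wt(\Bad(\omega)\setminus S)$ is at most
$$
B\eta^\kappa\sum_\pp\pi_\pp\log\Nm\pp\le\eps L/2,
$$
and Markov's inequality completes the proof.
\end{proof}

\section{Counting Rich Circles and Conics}\label{Curves}

In this section $K\subset\C$ need not be real. A \emph{M\"obius curve} is a curve
$$
azw+bz+cw+d=0,\qquad ad-bc\ne0,
$$
in $\C^2$. It is the graph of a M\"obius transformation. Hence its points have distinct $z$-coordinates and distinct $w$-coordinates, and any three of them determine it. A \emph{conic} always means a nondegenerate one, and is determined by any five of its points. In particular, a curve of either kind that contains five points of $K^2$ is defined over $K$.

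We treat the two families together, putting $s=2$ for M\"obius curves and $s=3$ for conics. Let $M(Q,t)$ denote the number of curves of the family that contain at least $t$ points of $Q$.

\begin{theorem}\label{Rich}
Let $P\subset K^2$ be a set of $m$ points of height at most $H$, and let $k\ge80m^\eps$. Then
$$
M(P,k)\le C^DH^\eps m^{s+\eps},
$$
where $C$ depends only on $\eps$.
\end{theorem}

It suffices to prove this with $H^{5\eps}$ in place of $H^\eps$, and then replace $\eps$ by $\eps/5$. We may assume that $M(P,k)>m^{s+\eps}$. We first select the subconfiguration. Once a set $Q$ has been chosen, we write $\mu(U)=|U|/|Q|$ for $U\subseteq Q$.

\begin{lemma}\label{Select}
Put $\Lambda=16^{3/\eps}$. There are a nonempty $Q\subseteq P$ and a real $t\ge80$ such that
\begin{equation}\label{eq:ratio}
\frac{M(Q,t)}{|Q|^{s+\eps}}\ge\frac{M(P,k)}{m^{s+\eps}},
\end{equation}
and such that, for every $U\subseteq Q$,
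\begin{equation}\label{eq:small}
M(U,t/16)\le\Lambda\,\mu(U)^{s+\eps}M(Q,t).
\end{equation}
\end{lemma}
\begin{proof}
Let $t_j=k/16^j$. Maximize
$$
\frac{M(Q,t_j)}{\Lambda^j|Q|^{s+\eps}}
$$
over all nonempty $Q\subseteq P$ and all integers $j\ge0$ with $t_j\ge5$, and put $t=t_j$. Comparison with $(P,0)$ gives (\ref{eq:ratio}), and shows that the maximum exceeds $1$. Since $M(Q,t_j)\le|Q|^5$, we get $\Lambda^j<m^3$, that is, $16^j<m^\eps$. Hence $t>80$, and $j+1$ is also admissible. Comparison with $(U,j+1)$ gives (\ref{eq:small}).
\end{proof}

Let $\Omega$ be the set of curves counted by $M(Q,t)$. By (\ref{eq:ratio}), it remains to show that
\begin{equation}\label{eq:goal}
|\Omega|\le C^DH^{5\eps}|Q|^s .
\end{equation}

\begin{proof}[Proof of (\ref{eq:goal}) for M\"obius curves]
We regard the equation of $\gamma\in\Omega$ as a bilinear form on $\PP^1\times\PP^1$. Let $\Bad(\gamma)$ be the set of primes modulo which this form is singular.

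Fix a prime $\pp$. A \emph{$z$-class} is the set of points of $Q$ whose $z$-coordinates have a given reduction in $\PP^1$, and $w$-classes are defined in the same way. Let $\pi_\pp|Q|^2$ be the number of ordered pairs of points that lie in a common $z$-class but have different $z$-coordinates, plus the corresponding number for $w$. If $z\ne z'$ have the same reduction, then either $\ord_\pp(z-z')>0$ or $\ord_\pp z<0$. Summing (\ref{eq:height}) over all pairs, we get
$$
\sum_\pp\pi_\pp\log\Nm\pp=O(L).
$$

For a $z$-class $V$, let $V^*$ be obtained from $V$ by deleting a largest subset on which $z$ is constant. Define $V^*$ similarly for $w$-classes. Each point of $V$ differs, in the relevant coordinate, from at least $|V^*|$ points of $V$. So, summing over the classes of both kinds,
$$
\sum_V\mu(V^*)^2\le\pi_\pp .
$$

Suppose that $\pp\in\Bad(\gamma)$. The reduced form has rank one, so it is the product of a linear form in $z$ and a linear form in $w$. Hence $\gamma\cap Q$ is covered by one $z$-class and one $w$-class. One of them, say $V$, contains at least $t/2$ points of $\gamma$. At most one of these points is deleted in forming $V^*$, so $|\gamma\cap V^*|\ge t/2-1\ge t/16$. By (\ref{eq:small}),
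$$
\Pr[\pp\in\Bad(\gamma)]\le\Lambda\sum_V\mu(V^*)^{2+\eps}\le\Lambda\pi_\pp^{1+\eps/2}.
$$
Lemma~\ref{Rare} now gives a set $S$ with $\wt(S)=O_\eps(L)$ such that half of the curves satisfy $\wt(\Bad(\gamma)\setminus S)\le\eps L$. We call these curves \emph{typical}.

Some two points $(z_1,w_1),(z_2,w_2)$ of $Q$ lie together on at least $|\Omega|/(2|Q|^2)$ typical curves. Each of these curves has an equation
\begin{equation}\label{eq:pencil}
(w-w_1)(z-z_2)-\lambda(w-w_2)(z-z_1)=0 ,
\end{equation}
with $\lambda\ne0$. Substituting a third point of $Q$ on the curve shows that $\lambda\in K$ and $h(\lambda)=O(L)$. Let $S_0$ be the set of primes at which one of $z_1,z_2,w_1,w_2$ is not integral, so $\wt(S_0)=O(L)$. If $\pp\notin S_0$ and $\ord_\pp\lambda>0$, then (\ref{eq:pencil}) reduces to the nonzero singular form $(w-w_1)(z-z_2)$. If instead $\ord_\pp\lambda<0$, we divide by $\lambda$, and the reduction is $(w-w_2)(z-z_1)$, up to sign. Therefore
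$$
\supp\lambda\subseteq S_0\cup\Bad(\gamma).
$$
By Lemma~\ref{Count}, applied to $S\cup S_0$, there are at most $C^DH^{5\eps}$ values of $\lambda$. Since $\lambda$ determines the curve, (\ref{eq:goal}) follows.
\end{proof}

\begin{proof}[Proof of (\ref{eq:goal}) for conics]
Let $\Bad(\gamma)$ be the set of primes $\pp\nmid2$ modulo which the ternary quadratic form of $\gamma$ is singular. Fix $\pp\nmid2$. A \emph{class} is now the set of points of $Q$ with a given reduction in $\PP^2$.

Let $\pi'_\pp|Q|^2$ be the number of ordered pairs of distinct points in a common class. Let $\pi''_\pp|Q|^3$ be the number of ordered non-collinear triples whose reductions are collinear. Put $\pi_\pp=\pi'_\pp+\pi''_\pp$, and $\pi_\pp=0$ for $\pp\mid2$. For each such pair or triple, either some coordinate is not $\pp$-integral, or $\pp$ divides a nonzero coordinate difference or the nonzero determinant of the triple. So again $\sum\pi_\pp\log\Nm\pp=O(L)$.

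For a line $\ell$ of the reduced plane, let $V_\ell$ be the set of points of $Q$ that reduce into $\ell$. Let $V_\ell^*$ be a smallest set that can be obtained from $V_\ell$ by deleting at most two classes and the points of at most one line of $K^2$. Choose a point of $V_\ell$, then a second one outside its class, and then a third one outside both classes and off the line through the first two. There are at least $|V_\ell^*|$ options at each step, and the resulting triple determines $\ell$. Hence
$$
\sum_\ell\mu(V_\ell^*)^3\le\pi''_\pp .
$$
Also, $\sum_U\mu(U)^2\le2\pi'_\pp$, where the sum is over the classes with $|U|\ge2$.

Suppose that $\pp\in\Bad(\gamma)$. The reduced form is a product of two linear forms, so $|\gamma\cap V_\ell|\ge t/2$ for some $\ell$. Either some class contains at least $t/16$ points of $\gamma$, or
$$
|\gamma\cap V_\ell^*|\ge t/2-t/8-2\ge t/16 .
$$
By (\ref{eq:small}),
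$$
\Pr[\pp\in\Bad(\gamma)]\le\Lambda\left((2\pi'_\pp)^{3/2}+(\pi''_\pp)^{1+\eps/3}\right)\le4\Lambda\pi_\pp^{1+\eps/3}.
$$
Apply Lemma~\ref{Rare} with $\eps/2$ in place of $\eps$. We get a set $S$ with $\wt(S)=O_\eps(L)$, and then three points $(z_i,w_i)$ of $Q$ that lie together on at least $|\Omega|/(2|Q|^3)$ conics with $\wt(\Bad(\gamma)\setminus S)\le\eps L/2$.

The vectors $(z_i,w_i,1)$ form a basis of $K^3$. In the corresponding coordinates, each of these conics has an equation
$$
X_1X_2+\lambda X_1X_3+\lambda'X_2X_3=0,\qquad\lambda\lambda'\ne0 .
$$
Two further points of the conic determine $\lambda,\lambda'$ by a nonsingular linear system, so $h(\lambda),h(\lambda')=O(L)$. Let $S_0$ consist of the primes dividing $2$, and those at which the change of basis, or its inverse, is not integral. Then $\wt(S_0)=O(L)$. For $\pp\notin S_0$, the reduced form is nonsingular only if all three of its coefficients are nonzero, that is, only if $\lambda$ and $\lambda'$ are $\pp$-units. So both supports lie in $S_0\cup\Bad(\gamma)$. By Lemma~\ref{Count}, each of $\lambda,\lambda'$ takes at most $C^DH^{5\eps/2}$ values. This proves (\ref{eq:goal}), and with it Theorem~\ref{Rich}.
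\end{proof}

To pass to incidences we use the planar case of polynomial partitioning.

\begin{lemma}[Guth and Katz~\cite{GK}]\label{Partition}
For any $m$ points in $\R^2$ and any integer $E\ge1$, there is a nonzero polynomial $f$ of degree at most $E$ such that $\R^2\setminus Z(f)$ has $O(E^2)$ connected components (cells), each containing $O(m/E^2)$ of the points.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{Circles} and~\ref{Conics}]
In the coordinates $z=x+iy$, $w=x-iy$, a circle of radius $r$ is a M\"obius curve with $ad-bc=-r^2$. These coordinates lie in $K(i)$, which has degree at most $2D$, and their logarithmic heights there are $O(L)$. So Theorem~\ref{Rich} applies to circles as well, after we decrease its $\eps$ by a constant factor and enlarge $C$.

Put $t=80m^\eps$ and $X=C^D(Hm)^\eps$. Then $M(U,t)\le X|U|^s$ for every $U\subseteq P$. For $t\le u\le|U|$, split $U$ into $g=\lfloor u/t\rfloor$ parts, each of size at most $2|U|/g$. A curve with $u$ points in $U$ has at least $t$ points in one of the parts, so
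$$
M(U,u)\le gX(2|U|/g)^s\le16Xt|U|^s/u .
$$
Summing over $u$, we get, for every $U\subseteq P$ and $\Gamma'\subseteq\Gamma$,
\begin{equation}\label{eq:weak}
I(U,\Gamma')\le Y\left(|U|^s+|\Gamma'|\right),\qquad Y=16Xt(1+\log m).
\end{equation}
This suffices when $n>m^s$. Two of our curves share at most four points, so any $j\le\sqrt m$ of them have at most $m+4\binom j2\le3m$ incidences with $P$. This suffices when $n<\sqrt m$.

In the remaining range, apply Lemma~\ref{Partition} with $E=\lfloor(m^s/n)^{1/(2s-1)}\rfloor$, and note that $1\le E\le\sqrt m$. At most $E$ curves are contained in $Z(f)$, and they contribute at most $3m$ incidences. Every other curve meets $Z(f)$ in at most $2E$ points, and enters at most $2E+2$ cells. Using (\ref{eq:weak}) in each cell, we see that these curves contribute
$$
O\left(Y\left(m^sE^{2-2s}+nE\right)\right)=O\left(Ym^{\frac s{2s-1}}n^{\frac{2s-2}{2s-1}}\right).
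$$
Since $Y=O_\eps(C^DH^\eps m^{3\eps})$, both theorems follow on replacing $\eps$ by $\eps/3$.
\end{proof}

\paragraph{Lower bounds.}
Write $[j]=\{1,\ldots,j\}$. Following Elekes~\cite{El}, take the $m=2k^2l$ points of $[k]\times[2kl]$, and the $n=kl^2$ lines $y=ax+b$ with $a\in[l]$, $b\in[kl]$. They have $kn=\Theta(m^{2/3}n^{2/3})$ incidences. None of the lines passes through the origin. So inversion in the unit circle turns them into circles, and turns the grid into rational points of height $O(m^2)$. Thus the main term of Theorem~\ref{Circles} is tight up to the factor $m^\eps$, already for $K=\Q$.

Now take the $m=3k^3l$ points of $[k]\times[3k^2l]$, and the $n=k^3l^3$ parabolas $y=ax^2+bx+c$ with $a\in[l]$, $b\in[kl]$, $c\in[k^2l]$. Each parabola contains $k$ of the points, so there are $\Theta(m^{1/2}n^{5/6})$ incidences. For $l=k^3$ this number is $k^{13}$, whereas $m^{2/3}n^{2/3}+m+n=O(k^{12})$. So Theorem~\ref{Circles} fails for parabolas.

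The two examples have $\Theta(m^2/k^3)$ and $\Theta(m^3/k^6)$ curves with $k$ points each. Taking $k$ to be a small power of $m$, we see that the exponents $s=2$ and $s=3$ in Theorem~\ref{Rich} cannot be lowered.

\paragraph{Remark.}
Put $F=C^D(Hm)^\eps$. For $k\ge2F$, Theorem~\ref{Circles} bounds the number of circles with at least $k$ points of $P$ by $O(F^3m^2/k^3+m/k)$. For $P=A\times A$, it bounds the number of M\"obius transformations that map at least $k$ elements of $A\subset K\subset\R$ into $A$ by $O(F^3|A|^4/k^3)$. For arbitrary sets, Solymosi and Tardos~\cite{SoT} obtained $O(|A|^6/k^5)$.

\section{Similar Triangles in $\R^3$ and $\R^4$}\label{Triangles}

Here the sieve shows that half of the triangles in an extremal configuration come in only a few sizes. The problem then reduces to the following known bound.

\begin{theorem}[Agarwal and Sharir~\cite{AgS}]\label{Congruent}
For every $\eps>0$, a set of $n$ points in $\R^4$ spans $O_\eps(n^{2+\eps})$ triangles congruent to any given triangle.
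\end{theorem}

We may take $d=4$. Fix a triangle whose squared sides are in the ratio $1:\alpha:\beta$. For $U\subseteq P$, let $T(U)$ be the number of ordered triples $(p_1,p_2,p_3)$ of distinct points of $U$ with
$$
|p_1-p_2|^2=W,\qquad|p_1-p_3|^2=\alpha W,\qquad|p_2-p_3|^2=\beta W
$$
for some $W$, which we call the \emph{size} of the triple. We may assume that $T(P)>0$. Then $\alpha$, $\beta$ and all the sizes lie in $K^\times$, and have logarithmic height $O(L)$.

Choose a nonempty $Q\subseteq P$ that maximizes $T(Q)/|Q|^{2+\eps}$. Let $\Omega$ be its set of triples, and again write $\mu(U)=|U|/|Q|$. Probabilities refer to a uniformly random element of $\Omega$.

\begin{lemma}\label{Three}
Let $U_1,U_2,U_3\subseteq Q$, not necessarily disjoint, with $|U_1|\le|U_2|\le|U_3|$. The probability that the three vertices lie, in some order, in $U_1$, $U_2$ and $U_3$ is at most
$$
162\,\mu(U_1)^\eps\mu(U_2)\mu(U_3).
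$$
\end{lemma}
\begin{proof}
We may assume that $U_1\ne\emptyset$. Fix one of the six orders. Choose independent uniformly random subsets $R_i\subseteq U_i$, each of size $|U_1|$. A triple of the given kind lies in $R=R_1\cup R_2\cup R_3$ with probability at least $\mu(U_1)^2/(\mu(U_2)\mu(U_3))$. On the other hand, the choice of $Q$ gives
$$
T(R)\le(3\mu(U_1))^{2+\eps}T(Q)\le27\mu(U_1)^{2+\eps}T(Q).
$$
We take expectations and sum over the six orders.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Similar}]
Let $S_0=\supp2\cup\supp\alpha\cup\supp\beta$, so $\wt(S_0)=O(L)$. For a triple of size $W$, put $\Bad=\supp W\setminus S_0$. Fix a prime $\pp\notin S_0$. The three squared sides of a triple then have the same order at $\pp$. We treat poles and zeros of $W$ separately.

\medskip\noindent
(i) \emph{Poles.} Let $\nu_\pp$ be the fraction of the points of $Q$ that are not $\pp$-integral. Then $\sum\nu_\pp\log\Nm\pp=O(L)$. If $\ord_\pp W<0$, no two vertices are both integral, so at least two vertices are non-integral. By Lemma~\ref{Three}, with $U_3=Q$,
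$$
\Pr[\ord_\pp W<0]\le162\,\nu_\pp^{1+\eps}.
$$

\medskip\noindent
(ii) \emph{Zeros.} Lift each point $p$ to $\varphi(p)=(1,p,|p|^2)\in K^6$. The lifted points lie on the quadric
$$
x_1^2+x_2^2+x_3^2+x_4^2-x_0x_5=0 ,
$$
whose bilinear form $B(x,y)=2\sum_{i=1}^4x_iy_i-x_0y_5-x_5y_0$ satisfies
$$
B(\varphi(p),\varphi(p'))=-|p-p'|^2 .
$$
Let $\bar p$ be the reduction of $\varphi(p)$, and write $p\sim p'$ if $B(\bar p,\bar p')=0$. The reduced quadric is a smooth quadric in $\PP^5$ over an algebraically closed field of odd characteristic, that is, a Klein quadric. We need two standard facts about it. Any three pairwise orthogonal points of it lie in a plane contained in it. Each line contained in it lies in exactly two such planes.

The first coordinate of $\varphi(p)$ is $1$, so the scalar used in reducing $\varphi(p)$ is $\pp$-integral. Hence $\ord_\pp|p-p'|^2>0$ implies $p\sim p'$. The converse holds when $p$ and $p'$ are both integral. Let $\rho_\pp|Q|^2$ be the number of ordered pairs $p\ne p'$ in $Q$ with $p\sim p'$. Distinct real points have nonzero distance, so (\ref{eq:height}) gives $\sum\rho_\pp\log\Nm\pp=O(L)$.

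Suppose that $\ord_\pp W>0$. Then the reductions of the three vertices are pairwise orthogonal. Call the set of points of $Q$ with a given reduction a \emph{class}. We distinguish two cases.

Suppose first that two vertices lie in the same class $U$. The third vertex then lies in the set $V_U\supseteq U$ of points that are related by $\sim$ to the points of $U$. Since $|U|\ge2$, at least half of the pairs in $U\times V_U$ consist of distinct points. So, summing over the classes with $|U|\ge2$,
$$
\sum_U\mu(U)\mu(V_U)\le2\rho_\pp ,
$$
and in particular $\mu(U)\le(2\rho_\pp)^{1/2}$. By Lemma~\ref{Three}, this case has probability at most
$$
162\sum_U\mu(U)^{1+\eps}\mu(V_U)\le162\,(2\rho_\pp)^{1+\eps/2}.
$$

Suppose next that the three reductions are distinct. They lie in a plane $\Pi$ of the quadric. Let $V_\Pi$ be the set of points of $Q$ that reduce into $\Pi$, and let $U_\Pi$ be obtained from $V_\Pi$ by deleting a largest class. At least two of the vertices lie in $U_\Pi$. The set $V_\Pi$ contains at least $|U_\Pi||V_\Pi|$ ordered pairs with distinct reductions. Each such pair is counted by $\rho_\pp$, and spans a line of the quadric, so it arises from at most two planes. Hence
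$$
\sum_\Pi\mu(U_\Pi)\mu(V_\Pi)\le2\rho_\pp .
$$
Exactly as before, this case has probability at most $162\,(2\rho_\pp)^{1+\eps/2}$.

\medskip

Put $\pi_\pp=\nu_\pp+\rho_\pp$ for $\pp\notin S_0$, and $\pi_\pp=0$ for $\pp\in S_0$. We have shown that
$$
\sum_\pp\pi_\pp\log\Nm\pp=O(L),\qquad\Pr[\pp\in\Bad]=O\left(\pi_\pp^{1+\eps/2}\right).
$$
Lemma~\ref{Rare} gives a set $S$ with $\wt(S)=O_\eps(L)$ such that half of the triples satisfy $\wt(\supp W\setminus(S\cup S_0))\le\eps L$. By Lemma~\ref{Count}, these triples have at most $C^DH^{5\eps}$ different sizes. Triples of equal size are congruent, so Theorem~\ref{Congruent} and the choice of $Q$ give
$$
\frac{T(P)}{n^{2+\eps}}\le\frac{T(Q)}{|Q|^{2+\eps}}=O_\eps\left(C^DH^{5\eps}\right).
$$
Replacing $\eps$ by $\eps/5$ completes the proof.
\end{proof}

\paragraph{Lower bounds.}
In a $\sqrt n\times\sqrt n$ integer grid, a constant fraction of the pairs of points form a leg of a right isosceles triangle of the grid. In the same way, $n$ integer points filling a disk in the plane $x+y+z=0$ span $\Omega(n^2)$ equilateral triangles. So the exponent $2$ in Theorem~\ref{Similar} is best possible.

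\section{Discussion}\label{Other}

\subsection{On flags and light-like lines}

The degenerate objects in our proofs belong to generalized flag varieties of the kind discussed in~\cite{KSSY}. M\"obius curves are the points of the group $PGL_2$, which is the complement of a quadric in $\PP^3$. This quadric is the product of two copies of the flag variety $\PP^1$. For circles, its points are the pairs of light-like lines $x\pm iy=\text{const}$. The curves through two given points form a projective line that meets the quadric twice. Avoiding the quadric modulo $\pp$ therefore makes the parameter $\lambda$ a $\pp$-unit, and units are scarce. The parabolas $y=ax^2+bx+c$ through two given points, with $a=0$ allowed, form an affine line. There the analogous condition only makes the parameter an integer, and integers are plentiful.

In Section~\ref{Triangles}, the incident triples of a point, a line and a plane of the Klein quadric are flags for the orthogonal group in six variables. The proof uses the fact that a light-like line extends to a totally isotropic plane in only two ways. In $\R^5$ there is a one-parameter family of extensions, and the argument stops. In that dimension, real points can span $\Theta(n^{7/3})$ congruent triangles~\cite{AgS}.

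\subsection{Conclusion and Future Research}\label{Conclusion}

We have determined the exponents for point--circle incidences, for the number of rich conics, and for similar triangles in $\R^3$ and $\R^4$, under the assumption (\ref{eq:class}).

The main open problem is to remove the factor $C^DH^\eps$, which enters only through Lemma~\ref{Count}. That lemma cannot be made independent of $D$ and $H$, so a new idea is needed. Number fields of degree proportional to $\log n$ are a natural test case. They lie just outside (\ref{eq:class}), and they are the source of the counterexamples to the unit distance conjecture (see the account in~\cite{So}).

Two further questions are open even over $\Q$. We do not know whether the term $m^{3/5}n^{4/5}$ in Theorem~\ref{Conics} can be replaced by $m^{2/3}n^{2/3}+m^{1/2}n^{5/6}$, which would match the examples above. We also do not know whether Theorem~\ref{Circles} extends to circles in $\R^3$.

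\end{document}
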